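\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\newtheorem*{spherethm}{Sphere theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gr}{Gr}
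\title{Compact Quotients and the Anosov Property on Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
An Anosov subgroup acts cocompactly on the complement of every balanced thickening of its limit set. For Kleinian groups the converse is false, because degenerate ends and cusps of maximal rank cannot be seen from the domain of discontinuity. We prove the converse in higher rank, outside an explicit class of exceptions. If a transverse group has a compact quotient, a single non-conical limit point produces a sphere in the flag manifold on which a Schubert class takes the value one. This forces the thickening to be one Schubert variety. For every other balanced thickening, the quotient is compact exactly when the group is Anosov. For the special linear groups over $\R$, $\C$ and $\HH$, the exceptions come from exactly seven projective spaces, those carrying a Hopf fibration. For complex simple groups they are the twistor fibrations, with one type in $\SO(7,\C)$ left undecided. Two examples, one governed by the signs of a Levi factor, show that transversality cannot be omitted.
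\end{abstract}

\maketitle
\section*{Introduction}

What does a compact quotient say about the group that produces it? Guichard--Wienhard~\cite{GW} and Kapovich--Leeb--Porti~\cite{KLP} remove a thickening of the limit set from a flag manifold, and prove that an Anosov group acts on what remains with compact quotient. The same open sets are domains of proper discontinuity for much larger classes of groups. Cano--L\'opez-Flores--Seade--Shaw~\cite{CLSS} compute the limiting dynamics behind this fact and give criteria for such a domain to be the largest one. They leave compactness aside. This article asks whether compactness forces the group to be Anosov.

On the Riemann sphere it does not. A lattice of translations of $\C$ has a compact quotient, and so do the singly degenerate surface groups of Bers~\cite{Bers}. Neither kind of group is convex cocompact. One might expect higher rank to allow still more examples. The opposite happens.

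Let $\K=\R$, $\C$ or $\HH$, and let $\Gamma<\PSL(2q,\K)$ be an infinite discrete group. Suppose that the ratio of the two middle singular values tends to infinity on $\Gamma$, and that distinct limit $q$-planes are transverse. Then $\Gamma$ acts properly on the complement of these planes in $\K\PP^{2q-1}$. The table records whether compactness of the quotient implies that $\Gamma$ is Anosov.
\begin{center}\small
\begin{tabular}{@{}lccccccccc@{}}
\toprule
$q$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$ & $8$ & $\ge9$\\\midrule
$\R$ & no & no & yes & no & yes & yes & yes & no & yes\\
$\C$ & no & no & yes & yes & yes & yes & yes & yes & yes\\
$\HH$ & no & yes & yes & yes & yes & yes & yes & yes & yes\\\bottomrule
\end{tabular}
\end{center}
The seven negative entries are the Hopf fibrations of projective spaces over spheres. Through them, Kleinian groups act on the projective space and bring their counterexamples along. In all other dimensions a theorem of homotopy theory rules out every counterexample.

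\medskip
We now state the general results. Let $G$ be a connected centre-free real semisimple group with restricted Weyl group $W$, and let $\Theta$ be a nonempty self-opposed set of simple roots. A discrete group $\Gamma<G$ is \emph{$\Theta$-transverse} if its Cartan gaps in $\Theta$ tend to infinity and distinct points of its limit set $\Lambda\subset G/P_\Theta$ are transverse. The class contains the Anosov groups, the relatively Anosov groups and all their subgroups. It need not consist of finitely generated groups.

A \emph{balanced ideal of type $\Theta$} is a down-set $I$ for the Bruhat order with $W=I\sqcup w_0I$, invariant on the left under the Weyl group of the Levi factor of $P_\Theta$. It attaches to each $\zeta\in G/P_\Theta$ a union $I(\zeta)$ of Schubert varieties. A $\Theta$-transverse group acts properly on
\[
\Omega_I=X\setminus\bigcup_{\zeta\in\Lambda}I(\zeta).
\]
Here $X$ is the full flag manifold, or any flag manifold from which the thickenings are pulled back. We say that $(\Theta,I)$ \emph{detects the Anosov property} if, for every infinite $\Theta$-transverse group $\Gamma$, the domain $\Omega_I$ is nonempty and
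\[
\Gamma\backslash\Omega_I\text{ is compact}\quad\Longleftrightarrow\quad\Gamma\text{ is $\Theta$-Anosov}.
\]
The implication from right to left is the cocompactness theorem of~\cite{KLP}. Call $I$ \emph{principal} if it has a single maximal element, so that $I(\zeta)$ is one Schubert variety.

\begin{thmx}\label{thmA}
If a balanced ideal $I$ of type $\Theta$ is not principal, then $(\Theta,I)$ detects the Anosov property.
\end{thmx}

A principal balanced ideal depends on only one simple root, and its thickenings are pulled back from the quotient of $G$ by a maximal parabolic subgroup (Lemma~\ref{lem:descent}). For the special linear groups we settle these ideals too. The \emph{projective ideals} of $\PSL(2q,\K)$ thicken a $q$-plane to the set of lines contained in it, or to the set of hyperplanes containing it.

\begin{thmx}\label{thmB}
Let $G=\PSL(n,\K)$. Every pair $(\Theta,I)$ detects the Anosov property, unless $I$ is projective and $\K\PP^{n-1}$ is one of
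\[
\R\PP^1,\quad\R\PP^3,\quad\R\PP^7,\quad\R\PP^{15},\quad\C\PP^1,\quad\C\PP^3,\quad\HH\PP^1.
\]
For each of these exceptions there is a non-elementary $\{\alpha_{n/2}\}$-transverse group which is not Anosov and has a nonempty compact quotient.
\end{thmx}

For $G=\PSO(2m,\C)$, $m\ge3$, thicken an isotropic line to the set of maximal isotropic subspaces of one family that contain it. We call these ideals, and their images under automorphisms of $G$, \emph{twistor ideals}. For $m=3$ they are the projective ideals of $\PSL(4,\C)$.

\begin{thmx}\label{thmC}
Let $G$ be a complex simple group of rank at least two. Every pair $(\Theta,I)$ detects the Anosov property, unless
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $I$ is a twistor ideal, or
\item $G=\SO(7,\C)$ and $I(\zeta)$ depends only on the isotropic $3$-plane of $\zeta$.
\end{enumerate}
In case \textup{(a)} there is a non-elementary group, transverse for the root defining $I$, which is not Anosov and has a nonempty compact quotient.
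\end{thmx}

We do not know what happens in case (b). For groups transverse in all simple roots, Theorems~\ref{thmB} and~\ref{thmC} have no exceptions in higher rank (Corollary~\ref{cor:borel}). Whenever the converse holds, a transverse group with compact quotient is word hyperbolic, undistorted and stable under small deformations. Each of these three conclusions fails on the Riemann sphere.

All three theorems rest on one construction. A transverse group is Anosov exactly when all its limit points are conical. Let $v$ be a minimal element of $W\setminus I$, and let $k$ be the real dimension of its Bruhat cell.

\begin{spherethm}
Suppose that $\Gamma\backslash\Omega_I$ is compact and that $\xi\in\Lambda$ is not conical. Then there is a continuous map $\phi:S^k\to G/P_\Theta$ which sends one point to $\xi$ and every other point to a flag transverse to $\xi$. The Schubert class determined by $v$ takes the value one on $\phi$, modulo two in general and up to sign for complex $G$.
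\end{spherethm}

This is Theorem~\ref{thm:sphere} together with Proposition~\ref{prop:class}. The sphere is a compactified Bruhat cell. At a point of the thickened limit set, $\phi$ is the corresponding limit flag. At a point of $\Omega_I$, it is a flag chosen equivariantly from $\xi$ and a metric. Compactness of the quotient makes the two definitions fit together, and they fit at $\xi$ because $\xi$ is not conical.

The closest earlier converse is due to Kapovich--Leeb~\cite{KL}. They characterise Anosov groups among uniformly regular groups by cocompactness on a bordification of the symmetric space, in analogy with the action of a Kleinian group on $\HH^3\cup\Omega$. We use only the flag manifold, and assume no rate of divergence. For reductive homogeneous spaces, Kassel--Tholozan~\cite{KT} derive sharpness, and in corank one the Anosov property, from cocompactness. Kassel--Morita--Tholozan~\cite{KMT} obstruct compact quotients of such spaces through the homotopy theory of sphere bundles. Our use of homotopy theory is similar in spirit. Nonemptiness of $\Omega_I$ was proved for suitable ideals in~\cite[\S8]{KLP}, by showing that thickenings cannot pack the flag manifold. The sphere above is a homotopical substitute for such a packing, and it exists even when the domain is nonempty. The exceptional examples are known constructions: the twistor lifts are those of Seade--Verjovsky~\cite{SV}, and compact quotients of $\C\PP^3$ with cusps appear in the work of Kato~\cite{Kato}.

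Section~\ref{sec:setting} fixes notation and states the results we quote. Section~\ref{sec:sphere} constructs the sphere, and Section~\ref{sec:class} computes its class and proves Theorem~\ref{thmA}. Sections~\ref{sec:linear} and~\ref{sec:complex} treat the special linear and the complex groups. Section~\ref{sec:levi} explains what changes without transversality, using the Levi dynamics of~\cite{CLSS}.

\section{Balanced thickenings and conical limit points}\label{sec:setting}
\subsection{The setting}
Fix a maximal compact subgroup $K<G$, a minimal parabolic subgroup $B=MAN$ with opposite $B^-=MAN^-$, and the simple restricted roots $\Delta$. Write $P_\Theta=L_\Theta N_\Theta$ and $K_\Theta=K\cap L_\Theta$, so that $P_\Theta=K_\Theta B$. Let $A_\Theta$ be the split centre of $L_\Theta$. The group $W_\Theta$ is generated by the reflections in $\Delta\setminus\Theta$. Put
\[
F=G/P_\Theta,\qquad\xi_0=P_\Theta,\qquad\xi_0^-=w_0\xi_0,\qquad\A=N_\Theta\,\xi_0^-.
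\]
The open cell $\A\cong N_\Theta$ is the set of flags transverse to $\xi_0$.

Projections between flag manifolds have compact fibres. Pulling back a domain therefore changes neither its nonemptiness nor the compactness of its quotient, and we work on $X=G/B$ throughout. Put $C_u=BuB/B$ and $C^u=B^-uB/B$ for $u\in W$. The group $U_u=N\cap uN^-u^{-1}$ acts simply transitively on $C_u$, and
\begin{equation}\label{eq:bruhat}
\overline{C_u}=\bigcup_{u'\le u}C_{u'},\qquad
C_u\cap C^{u'}\ne\varnothing\iff u'\le u,\qquad C_u\cap C^u=\{uB\}.
\end{equation}
Every Schubert variety has a fundamental class modulo two~\cite{DKV}, and an integral one when $G$ is complex.

Let $I$ be a balanced ideal of type $\Theta$. Its thickenings are the compact sets $I(g\xi_0)=g\bigcup_{u\in I}C_u$. Since $w_0I=W\setminus I$,
\begin{equation}\label{eq:opposite}
I(\xi_0^-)=\bigcup_{u\notin I}C^u.
\end{equation}
By~\eqref{eq:bruhat} this set misses $I(\xi_0)$. Hence \emph{transverse flags have disjoint thickenings}.

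\subsection{Transverse groups}
A sequence $g_m=\kappa_m\exp(\mu_m)\kappa'_m$, written in Cartan form, is \emph{contracting from $\zeta^-$ to $\zeta^+$} if
\[
\alpha(\mu_m)\to\infty\quad(\alpha\in\Theta),\qquad\kappa_m\xi_0\to\zeta^+,\qquad\kappa_m'^{-1}\xi_0^-\to\zeta^-.
\]
Its inverse sequence is contracting from $\zeta^+$ to $\zeta^-$. The following facts are in~\cite[\S6]{KLP}, and also follow from the destination formula~\cite[Theorems~1.5 and~6.4]{CLSS}.

\begin{lemma}\label{lem:contract}
Let $(g_m)$ be contracting from $\zeta^-$ to $\zeta^+$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item If $\eta_m\to\eta$ in $F$ and $\eta$ is transverse to $\zeta^-$, then $g_m\eta_m\to\zeta^+$.
\item If $y_m\to y$ in $X$ and $y\notin I(\zeta^-)$, every accumulation point of $(g_my_m)$ lies in $I(\zeta^+)$.
\end{enumerate}
\end{lemma}

Let $\Gamma$ be infinite and $\Theta$-transverse. Every sequence of distinct elements has a contracting subsequence, and the limit set $\Lambda$ is the compact invariant set of the resulting flags $\zeta^\pm$. The thickenings $I(\zeta)$, $\zeta\in\Lambda$, are pairwise disjoint. By Lemma~\ref{lem:contract}(ii), the action on their open complement $\Omega_I$ is proper.

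\begin{definition}
A point $\xi\in\Lambda$ is \emph{conical} if some sequence $(\gamma_m)$ in $\Gamma$ is contracting from a flag $\zeta^-$ to $\xi$, and $\gamma_m^{-1}\xi$ converges to a flag different from $\zeta^-$.
\end{definition}

Since $\gamma_m^{-1}\eta\to\zeta^-$ for all $\eta\in\Lambda\setminus\{\xi\}$, this is the usual notion for the convergence action on $\Lambda$.

\begin{theorem}[Kapovich--Leeb--Porti]\label{thm:KLP}
Let $\Gamma$ be infinite and $\Theta$-transverse.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\Gamma$ is $\Theta$-Anosov if and only if every point of $\Lambda$ is conical.
\item If $\Gamma$ is $\Theta$-Anosov, then $\Gamma\backslash\Omega_I$ is compact.
\end{enumerate}
\end{theorem}

Part (i) is in~\cite[Theorem~1.1 and \S5]{KLP17}, and rests on the characterisation of hyperbolic groups by Bowditch~\cite{Bowditch} and Tukia~\cite{Tukia}. It includes the elementary cases. A single limit point is not conical. A group with two limit points is virtually generated by an element contracting from one to the other, and is Anosov. Part (ii) is~\cite[Theorem~7.12]{KLP}.

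\section{The sphere at a non-conical point}\label{sec:sphere}
\subsection{Minimal cells}
Fix a minimal element $v$ of $W\setminus I$, and put
\[
w=w_0v,\qquad x_0=vB,\qquad k=\dim_\R C_v,\qquad O=P_\Theta x_0.
\]
Multiplication by $w_0$ reverses the Bruhat order, so $w$ is maximal in $I$. Both $I$ and its complement are $W_\Theta$-invariant. Thus $v$ is the shortest element of $W_\Theta v$, and $w$ is the longest element of $W_\Theta w$. It follows that $U_v\subseteq N_\Theta$ and that $\overline{C_w}$ is $P_\Theta$-invariant. For $\zeta=g\xi_0$ we may therefore write
\[
O(\zeta)=gO,\qquad X_w(\zeta)=g\overline{C_w}\subseteq I(\zeta).
\]
The minimal cell $C_v$ meets each transverse thickening exactly once.

\begin{lemma}\label{lem:cell}
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $O=K_\Theta C_v$ is disjoint from $I(\xi_0)$. Both $\overline{C_v}\setminus C_v$ and $\overline O\setminus O$ lie in $I(\xi_0)$.
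\item The map $p:\A\to C_v$, $p(n\xi_0^-)=nx_0$ for $n\in N_\Theta$, is a submersion, and
\[
I(\zeta)\cap C_v=X_w(\zeta)\cap C_v=\{p(\zeta)\}\qquad(\zeta\in\A).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first equality follows from $P_\Theta=K_\Theta B$. The set $I(\xi_0)$ is $P_\Theta$-invariant and misses $C_v$. It contains every cell below $v$, by minimality. Finally $\overline O=K_\Theta\overline{C_v}$, because $K_\Theta$ is compact.

(ii) The group $N_\Theta$ lies between $U_v$ and $B$, so it is transitive on $C_v$. The map $p$ is $N_\Theta$-equivariant, hence a submersion, and it suffices to treat $\zeta=\xi_0^-$. By~\eqref{eq:bruhat}, the cell $C_v$ meets $C^u$ only for $u\le v$. The only such $u$ outside $I$ is $v$. Now~\eqref{eq:opposite} gives $I(\xi_0^-)\cap C_v=\{x_0\}$. Also $x_0=w_0wB\in X_w(\xi_0^-)$.
\end{proof}

\subsection{An equivariant choice of transverse flag}
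In $\K\PP^{2q-1}$, the next lemma has a simple form. Given a metric, a $q$-plane $\zeta$ and a line $x\not\subset\zeta$, it selects the $q$-plane $x\oplus(x+\zeta)^\perp$.

\begin{lemma}\label{lem:choice}
On the space of triples $(o,x,\zeta)\in G/K\times X\times F$ with $x\in O(\zeta)$, there is a continuous $G$-equivariant map $s$ to $F$ such that $s(o,x,\zeta)$ is transverse to $\zeta$ and $x\in I(s(o,x,\zeta))$.
\end{lemma}
\begin{proof}
The group $G$ is transitive on $G/K\times F$, with stabiliser $K_\Theta$. It is enough to construct a continuous $K_\Theta$-equivariant map $s:O\to\A$ with $x\in I(s(x))$. Put
\[
s(\kappa ux_0)=\kappa u\xi_0^-\qquad(\kappa\in K_\Theta,\ u\in U_v).
\]
Suppose that $\kappa ux_0=\kappa'u'x_0$. Since $K_\Theta$ normalises $N_\Theta$, the points $\kappa x_0$ and $\kappa'x_0$ lie in one $N_\Theta$-orbit. Both are fixed by $A_\Theta$. A one-parameter subgroup of $A_\Theta$ contracts $N_\Theta$, so such an orbit contains at most one fixed point. Hence $\kappa'=\kappa m$ with $m\in K\cap vBv^{-1}=M$. The group $M$ normalises $U_v$ and fixes $x_0$ and $\xi_0^-$. Therefore $u=mu'm^{-1}$ and $\kappa u\xi_0^-=\kappa'u'\xi_0^-$, so $s$ is well defined.

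By Lemma~\ref{lem:cell}(i), $C_v$ is closed in $O$. Thus $K_\Theta\times C_v\to O$ is a proper surjection, and $s$ is continuous. The incidence condition follows from $x_0\in I(\xi_0^-)$.
\end{proof}

\subsection{The construction}
Identify $S^k$ with the one-point compactification $C_v\cup\{\infty\}$.

\begin{definition}\label{def:spherical}
An \emph{incidence sphere} for $(\Theta,I,v)$ is a continuous map $\phi:S^k\to F$ such that
\[
\phi(\infty)=\xi_0,\qquad\phi(x)\in\A\ \text{ and }\ x\in I(\phi(x))\quad\text{for all }x\in C_v.
\]
\end{definition}

\begin{theorem}\label{thm:sphere}
Let $\Gamma$ be infinite and $\Theta$-transverse, with $\Gamma\backslash\Omega_I$ compact. Suppose that some limit point is not conical, or that $\Omega_I$ is empty. Then $(\Theta,I,v)$ has an incidence sphere, for every minimal element $v$ of $W\setminus I$.
\end{theorem}
\begin{proof}
After conjugating $\Gamma$, we may assume that $\xi_0\in\Lambda$, and that $\xi_0$ is not conical if $\Omega_I\ne\varnothing$.

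\emph{Step 1: the map.} The action on $\Omega_I$ is proper and cocompact, so there is a continuous equivariant map $o:\Omega_I\to G/K$. To obtain one, take a compactly supported continuous function $\chi\ge0$ on $\Omega_I$ which is positive somewhere on every orbit. Let $o(x)$ be the barycentre of the points $\gamma K$ with weights $\chi(\gamma^{-1}x)$. Put $\phi(\infty)=\xi_0$, and for $x\in C_v$ put
\[
\phi(x)=\begin{cases}s(o(x),x,\xi_0),&x\in\Omega_I,\\ \zeta,&x\in I(\zeta)\text{ with }\zeta\in\Lambda.\end{cases}
\]
In the second case $\zeta$ is unique. It differs from $\xi_0$, because $C_v$ misses $I(\xi_0)$, and is therefore transverse to $\xi_0$. So $\phi$ satisfies the conditions of Definition~\ref{def:spherical}, apart from continuity.

The map is continuous on the open set $C_v\cap\Omega_I$. A sequence leaving every compact subset of $C_v$ accumulates only in $I(\xi_0)$, by Lemma~\ref{lem:cell}(i). It therefore remains to prove the following claim:
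\begin{equation}\label{eq:claim}
x_m\in C_v,\quad x_m\to x\in I(\zeta),\quad\zeta\in\Lambda\qquad\Longrightarrow\qquad\phi(x_m)\to\zeta.
\end{equation}
Since $F$ is compact, we may pass to subsequences freely.

\emph{Step 2: points of the thickened limit set.} Suppose that $x_m\in I(\zeta_m)$ with $\zeta_m\in\Lambda$, and that $\zeta_m\to\zeta'$. Then $x\in I(\zeta')$, so $\zeta'=\zeta$ by disjointness. This proves~\eqref{eq:claim} for such sequences.

\emph{Step 3: points of the domain.} Suppose now that $x_m\in\Omega_I$. By cocompactness we may write
\[
x_m=\gamma_my_m,\qquad\gamma_m\in\Gamma,\qquad y_m\to y\in\Omega_I.
\]
Since $x\notin\Omega_I$, the elements $\gamma_m$ leave every finite set. After extraction they are contracting from $\zeta^-$ to $\zeta^+$, with $\zeta^\pm\in\Lambda$. Lemma~\ref{lem:contract}(ii) gives $x\in I(\zeta^+)$, so $\zeta^+=\zeta$. We claim that
\begin{equation}\label{eq:back}
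\gamma_m^{-1}\xi_0\longrightarrow\zeta^-.
\end{equation}
If $\zeta\ne\xi_0$, the flags $\xi_0$ and $\zeta^+$ are transverse, and Lemma~\ref{lem:contract}(i) applies to the inverse sequence. If $\zeta=\xi_0$, any other accumulation point of $(\gamma_m^{-1}\xi_0)$ would make $\xi_0$ conical. This proves~\eqref{eq:back}.

We have $y_m\in O(\gamma_m^{-1}\xi_0)$, so $y\in\overline{O(\zeta^-)}$. As $y\notin I(\zeta^-)$, Lemma~\ref{lem:cell}(i) gives $y\in O(\zeta^-)$. Equivariance and continuity of $s$ and $o$ now give
\[
\gamma_m^{-1}\phi(x_m)=s(o(y_m),y_m,\gamma_m^{-1}\xi_0)\longrightarrow s(o(y),y,\zeta^-).
\]
The limit is transverse to $\zeta^-$. By Lemma~\ref{lem:contract}(i), $\phi(x_m)\to\zeta^+=\zeta$.
\end{proof}

Together with Theorem~\ref{thm:KLP}, this reduces the problem to a question in which no discrete group appears.

\begin{corollary}\label{cor:criterion}
If $(\Theta,I,v)$ has no incidence sphere for some minimal element $v$ of $W\setminus I$, then $(\Theta,I)$ detects the Anosov property.
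\end{corollary}

\section{The Schubert class of the sphere}\label{sec:class}
\subsection{The intersection number}
For $x\in X$ put
\[
Z_x=\{\zeta\in F:x\in X_w(\zeta)\}.
\]
We have $Z_{gx}=gZ_x$, and for the base point $x=B$ this set is the Schubert variety $\overline{Bw^{-1}\xi_0}$. By Lemma~\ref{lem:cell}(ii),
\begin{equation}\label{eq:fibre}
Z_{x_0}\cap\A=p^{-1}(x_0).
\end{equation}
Hence these varieties have codimension $k$. Since $G$ is connected, they all have the same Poincar\'e dual class
\[
\tau\in H^k(F;R),
\]
where $R=\FF_2$ in general and we may take $R=\Z$ when $G$ is complex.

\begin{proposition}\label{prop:class}
If $\phi$ is an incidence sphere, then $\phi^*\tau$ generates $H^k(S^k;R)$.
\end{proposition}
\begin{proof}
Write $Z=Z_{x_0}$. By Lemma~\ref{lem:cell}(ii), the incidence condition says that $p\circ\phi$ is the identity of $C_v$. Moreover $\xi_0\notin Z$, since $x_0\notin I(\xi_0)$. Thus $\phi^{-1}(Z)=\{x_0\}$.

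The class $\tau$ is the image of the class $\tilde\tau\in H^k(F,F\setminus Z)$ dual to the fundamental class of $Z$. By~\eqref{eq:fibre}, the restriction of $\tilde\tau$ to $(\A,\A\setminus Z)$ is the Thom class of a fibre of the submersion $p$. It is therefore the pullback under $p$ of a generator of $H^k(C_v,C_v\setminus\{x_0\})$. Pulling back by $\phi$ returns this generator. By excision, $\phi^*\tilde\tau$ generates $H^k(S^k,S^k\setminus\{x_0\})\cong H^k(S^k)$.
\end{proof}

\begin{proposition}\label{prop:principal}
If $(\Theta,I,v)$ has an incidence sphere, then $I=\{u:u\le w\}$ and $W\setminus I=\{u:u\ge v\}$.
\end{proposition}
\begin{proof}
Let $x\in I(\xi_0)$. The class $\tau$ vanishes on $F\setminus Z_x$, while $\phi^*\tau\ne0$. Hence $\phi(z)\in Z_x$ for some $z\in S^k$, that is,
\[
x\in X_w(\phi(z))\subseteq I(\phi(z)).
\]
The thickenings of $\xi_0$ and $\phi(z)$ meet, so these two flags are not transverse. Therefore $z=\infty$ and $x\in X_w(\xi_0)$. This proves $I(\xi_0)=\overline{C_w}$. Multiplication by $w_0$ gives the second equality.
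\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Combine Corollary~\ref{cor:criterion} and Proposition~\ref{prop:principal}.
\end{proof}

\subsection{Principal ideals}
Two facts about the Bruhat order restrict the remaining cases. The first is known for splitting pairs of intervals; see~\cite{Reading}. The second is close to the results on disjoint Schubert varieties in~\cite{MOS,HLL}. We include the short proofs.

\begin{lemma}\label{lem:descent}
Suppose that $I=\{u:u\le w\}$. Then $v$ has exactly one left descent $s_\alpha$ and exactly one right descent $s_\beta$. The root $\alpha$ lies in $\Theta$ and is self-opposed. The ideal has type $\{\alpha\}$, and its thickenings are pulled back from $G/P_{\{\beta\}}$.
\end{lemma}
\begin{proof}
Suppose that $s\ne t$ are left descents of $v$. Then $sv,tv\in I$, so $sv,tv\le w$. Every maximal parabolic subgroup $W'$ of $W$ contains $s$ or $t$. Hence the shortest element of $W'v$ is at most the shortest element of $W'w$. Deodhar's criterion~\cite[Theorem~2.6.1]{BB} gives $v\le w$, a contradiction. The same argument works on the right.

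Thus $v$ is shortest in both $W_{\{\alpha\}}v$ and $vW_{\{\beta\}}$. Passing to shortest coset representatives preserves the order. So $W\setminus I=\{u:u\ge v\}$ is invariant under $W_{\{\alpha\}}$ on the left and under $W_{\{\beta\}}$ on the right. The reflection $s_\alpha$ is the only simple reflection that does not preserve $I$ on the left, so $\alpha\in\Theta$. Since $w_0I$ is the complement of $I$, conjugation by $w_0$ fixes $s_\alpha$.
\end{proof}

The projection $F\to G/P_{\{\alpha\}}$ preserves transversality and thickenings. It therefore carries incidence spheres to incidence spheres. \emph{When looking for the possible ideals, we may assume that $\Theta=\{\alpha\}$.}

Now let $G$ be simple, with Coxeter number $h$. Colour the simple reflections with two colours so that reflections of the same colour commute. A \emph{run} of a word is a maximal block of consecutive letters of one colour.

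\begin{lemma}\label{lem:coxeter}
Every reduced word for $v$ has at least $h/2$ runs. In particular $\ell(v)\ge h/2$.
\end{lemma}
\begin{proof}
Let $c_+$ and $c_-$ be the products of the two colour classes. Both alternating products $c_+c_-c_+\cdots$ and $c_-c_+c_-\cdots$ with $h$ factors are reduced expressions for $w_0$~\cite[Chapter~V, \S6, Exercise~2]{Bourbaki}.

Suppose that a reduced word for $v$ has $r$ runs, with $2r<h$. Choose the expression for $w_0$ whose last factor has the colour of the first run. Write $w_0=ab$, where $b$ consists of the last $r$ factors. Each run is a product of distinct commuting reflections, so the subword property gives $v\le b^{-1}$. The element $a$ has at least $r+1$ factors, so also $v\le a$. Then
\[
v\le a=w_0b^{-1}\le w_0v=w.
\]
This is impossible, because $w\in I$ and $v\notin I$.
\end{proof}

\begin{corollary}\label{cor:borel}
Let $G$ be a complex simple group of rank at least two, or $\PSL(n,\K)$ with $n\ge3$. Then $(\Delta,I)$ detects the Anosov property for every balanced ideal $I$.
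\end{corollary}
\begin{proof}
Here $h\ge3$, so $\ell(v)\ge2$. The cohomology of $G/B$ is generated by the Schubert classes of length one, over $\mathbb Q$ in the first case and over $\FF_2$ in the second. Hence $\tau$ is a sum of products of classes of positive degree, and such products vanish on a sphere. Apply Proposition~\ref{prop:class} and Corollary~\ref{cor:criterion}.
\end{proof}

\section{Special linear groups and Hopf fibrations}\label{sec:linear}
We use two consequences of Bott periodicity.
\begin{enumerate}[label=\textup{(P\arabic*)},nosep]
\item A real vector bundle over $S^k$ can have a nonzero Stiefel--Whitney class $w_k$ only if $k\in\{1,2,4,8\}$~\cite[Theorem~1]{Milnor}.
\item The Chern class $c_d$ of a complex vector bundle over $S^{2d}$ is divisible by $(d-1)!$~\cite{Bott}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Put $\delta=\dim_\R\K$. Suppose that $(\Theta,I)$ does not detect the Anosov property. By Corollary~\ref{cor:criterion} there is an incidence sphere $\phi$, and $I$ is principal. The root $\alpha$ of Lemma~\ref{lem:descent} is self-opposed. Hence $n=2q$ and $\alpha=\alpha_q$, and we may take $F=\Gr(q,\K^{2q})$. Here $h=2q$ and $k=\delta\ell(v)$.

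\emph{The ideal.} Let $S$ be the tautological bundle of $F$. The ring $H^*(F;\FF_2)$ is generated by the classes $w_{\delta i}(S)$, $1\le i\le q$. Since $\phi^*\tau\ne0$ and products vanish on a sphere,
\begin{equation}\label{eq:sw}
\ell(v)\le q,\qquad w_k(\phi^*S)\ne0.
\end{equation}
A permutation with one descent on each side exchanges two adjacent blocks, say of sizes $a$ and $b$. Its length is $ab$. Its reduced words are read from an $a\times b$ rectangle, in which the index of a reflection increases by one along rows and decreases by one down columns. Reading along antidiagonals gives a reduced word with $a+b-1$ runs. By Lemma~\ref{lem:coxeter} and~\eqref{eq:sw},
\[
q\le a+b-1\le ab\le q.
\]
Thus $\{a,b\}=\{1,q\}$, and $v$ is $s_qs_{q-1}\cdots s_1$ or $s_qs_{q+1}\cdots s_{2q-1}$. In the first case $I=\{u:u(1)\le q\}$, which thickens a $q$-plane to the set of its lines. The second case is dual. So $I$ is projective and $k=\delta q$.

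\emph{The dimension.} If $\K=\R$, then~\eqref{eq:sw} and (P1) give $q\in\{1,2,4,8\}$. Otherwise $\phi^*S$ is a complex bundle, and $w_k$ is the reduction of $c_{k/2}$ modulo two. Then (P2) gives $k\le4$. This leaves the seven listed spaces.

\emph{The examples.} In each of the seven cases, $\K^q$ is a normed division algebra $\mathbb D$ of real dimension $k$. The points of $\mathbb D\PP^1=S^k$ are pairwise transverse $q$-planes of $\K^{2q}=\mathbb D^2$. They are the fibres of the Hopf fibration
\[
\pi:\K\PP^{2q-1}\longrightarrow S^k.
\]
The group $\Spin(k+1,1)$ acts linearly on $\mathbb D^2$ and induces the M\"obius action on the base. Its Cartan subgroup has two eigenvalues, each of multiplicity $q$. Every discrete subgroup is therefore $\{\alpha_q\}$-transverse, with its classical limit set, and $\Omega_I$ is the preimage under $\pi$ of its classical domain of discontinuity.

Take a Klein combination $\Z^k*\Z$ of a lattice of translations of $\R^k$ with a loxodromic element. Its fundamental domain on $S^k$ is a parallelepiped with two balls removed, so its quotient is nonempty and compact. The parabolic fixed point is not conical, so the group is not Anosov. Duality gives the example for the other projective ideal.
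\end{proof}

On $\Gr(j,\C^{2q})$ with $j$ odd, the condition $\dim(S\cap\zeta)>j/2$ defines a balanced thickening of the $q$-plane $\zeta$. Its complement is the domain called $\Omega^\star_j$ in~\cite[\S8]{CLSS}.

\begin{corollary}\label{cor:grass}
Let $q\ge3$, let $j<2q$ be odd, and let $\Gamma<\PSL(2q,\C)$ be infinite and $\{\alpha_q\}$-transverse. Then $\Gamma\backslash\Omega^\star_j$ is compact if and only if $\Gamma$ is $\{\alpha_q\}$-Anosov.
\end{corollary}

For a unitary twist of a Kleinian group $\Gamma_0$, as in~\cite{CLSS}, the condition is that $\Gamma_0$ be convex cocompact. The twist decides whether $\Omega^\star_j$ is the largest domain~\cite[Theorem~8.6]{CLSS}, but it has no influence on compactness.

\section{Complex groups and twistor fibrations}\label{sec:complex}
Let $G$ be complex and simple, of rank at least two. Suppose that $\phi$ is an incidence sphere with $\Theta=\{\alpha\}$, and put $d=\ell(v)$. Then $k=2d$ and $d\ge h/2>1$. The class $\phi^*\tau$ is an integral generator, so it remains nonzero modulo every prime.

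Write $F=\widetilde K/U$, where $\widetilde K$ is the simply connected compact form and $U$ is the compact Levi subgroup. Then $[U,U]$ is a product of simply connected simple groups, which we call the \emph{Levi factors}. The torsion primes of $\widetilde K$ are as follows~\cite{Borel61}: none in types $A$ and $C$; at most $2$ in types $B$, $D$ and $G_2$; $2$ and $3$ in types $F_4$, $E_6$ and $E_7$; and $2$, $3$ and $5$ in type $E_8$.

\begin{lemma}\label{lem:levi}
Let $p$ be a prime which is not a torsion prime of $\widetilde K$. There are a Levi factor $H$ and a map $S^{2d}\to BH$ under which a polynomial generator of $H^*(BH;\FF_p)$ has nonzero pullback. In particular, $d$ is a degree of the Weyl group of $H$. If $H$ is classical, then $d\le p$ or $H$ has type $D_d$.
\end{lemma}
\begin{proof}
Neither $\widetilde K$ nor $U$ has $p$-torsion. By Borel's theorems~\cite{Borel53,Borel61}, the map $H^*(BU;\FF_p)\to H^*(F;\FF_p)$ is onto. Also each $H^*(BH;\FF_p)$ is a polynomial ring, with generators in twice the degrees of the Weyl group.

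The composite $S^{2d}\to F\to BU$ is therefore nonzero in positive-degree cohomology modulo $p$. Since $U/[U,U]$ is a circle and $2d\ge4$, it lifts to $B[U,U]$. Products vanish on a sphere, so some generator of some factor has nonzero pullback.

For classical $H$, the generators can be taken to be Chern classes of the standard representation, together with the Euler class of degree $2r$ in type $D_r$. By (P2), the class $c_d$ can be nonzero modulo $p$ only if $d\le p$.
\end{proof}

We need two Steenrod operations in the exceptional groups. They follow by transgression from the decompositions of Mimura--Toda~\cite{MT}. Up to units and decomposable classes, the generators $y_i$ of cohomological degree $i$ satisfy
\begin{equation}\label{eq:steenrod}
\begin{aligned}
y_{18}=\mathcal P^1y_{10},\quad y_{24}&=\mathcal P^1y_{16}&&\text{in }H^*(BE_6;\FF_5),\\
y_{36}&=\mathcal P^1y_{16}&&\text{in }H^*(BE_7;\FF_{11}).
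\end{aligned}
\end{equation}
The classes on the left of these equalities thus vanish on every sphere of their own dimension.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Suppose that $(\Theta,I)$ does not detect the Anosov property. By Sections~\ref{sec:sphere} and~\ref{sec:class}, the ideal is principal and we are in the situation above. Type $A$ is covered by Theorem~\ref{thmB}. In the other types we compare $d\ge h/2$ with Lemma~\ref{lem:levi}.

\emph{Type $C_m$, $m\ge2$.} Here $d\ge m$, while $p=2$ gives $d\le2$. So $m=d=2$, and $F$ is $\C\PP^3$ or a three-dimensional quadric. Then $\tau$ is a rational multiple of the square of the hyperplane class, which vanishes on a sphere. This case does not occur.

\emph{Type $B_m$, $m\ge3$.} Here $d\ge m$, while $p=3$ gives $d\le3$. So $m=d=3$. The only Levi factor with a degree equal to $3$ is $A_2$, and then $F$ is the variety of isotropic $3$-planes. This is case (b).

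\emph{Type $D_m$, $m\ge4$.} Here $d\ge m-1$, and we take $p=3$. If $m\ge5$, then $d>3$, so $H$ has type $D_d$ and $d=m-1$. If $m=4$, then $d=3$ and $H$ has type $A_3=D_3$. Up to triality, $F$ is in both cases the quadric of isotropic lines, and $\alpha=\alpha_1$. The shortest representatives of $W_\Theta\backslash W$ of length $m-1$ are
\[
s_1\cdots s_{m-2}s_{m-1}\qquad\text{and}\qquad s_1\cdots s_{m-2}s_m.
\]
By Lemma~\ref{lem:descent}, the thickenings are pulled back from one family of maximal isotropic subspaces. On that variety $P_\Theta$ has two orbits, according to whether the subspace contains the given line. The thickening is the closed orbit, so $I$ is a twistor ideal.

\emph{Type $G_2$.} Here $d\ge3$, but the Levi factor $A_1$ has only the degree $2$.

\emph{Types $F_4$, $E_6$ and $E_7$.} Here $d\ge6$, $6$ and $9$ respectively, and we take $p=5$. There is no Levi factor of type $D_d$, so $H$ is not classical. This leaves $E_6\subset E_7$, with $d=9$ or $12$. Both are excluded by~\eqref{eq:steenrod}.

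\emph{Type $E_8$.} Here $d\ge15$, and we take $p=11$. The only possibility is $H=E_7$ with $d=18$, which is excluded by~\eqref{eq:steenrod}.

It remains to give the examples in case (a). Give $\C^{2m}$ a real structure of signature $(2m-1,1)$. If $x$ is a maximal isotropic subspace, then $x\cap\bar x$ is the complexification of a real isotropic subspace, so it has dimension at most one. It is nonzero, since otherwise $x$ would define an orthogonal complex structure on $\R^{2m-1,1}$. Hence $x\mapsto x\cap\bar x$ maps each family of maximal isotropic subspaces to the sphere $S^{2m-2}$ of real isotropic lines. The fibres of this twistor map are the thickenings.

Discrete subgroups of $\SO_0(2m-1,1)$ are $\{\alpha_1\}$-transverse, and $\Omega_I$ is the preimage of the classical domain of discontinuity. The group $\Z^{2m-2}*\Z$ from the proof of Theorem~\ref{thmB} has a nonempty compact quotient and is not Anosov.
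\end{proof}

\section{Compact quotients without transversality}\label{sec:levi}
\subsection{A regular group}
Divergence of the Cartan gaps is not enough, even for an ideal which is not principal. The following groups occur in~\cite{DT} for $\K=\R$.

\begin{example}
Let $\K=\R$ or $\C$. Let $\Gamma$ be a lattice in the group of transvections $x\mapsto x+\lambda(x)e_1$ of $\K^3$, where $\lambda(e_1)=0$. The singular values have the form $t,1,t^{-1}$, so both gaps diverge. The limit set consists of all flags whose point is $[e_1]$.

The balanced ideal $\{e,s_1,s_2\}$ thickens a flag to the set of flags with the same point or the same line. Hence $\Omega_I$ consists of the flags whose line misses $[e_1]$. It is a $\K\PP^1$-bundle over $\K^2$, and $\Gamma$ acts on the base as a lattice of translations. The quotient is compact, but $\Gamma$ is not word hyperbolic.
\end{example}

\subsection{A domain selected by Levi signs}
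The domain in the preceding example contains no thickening. The next one does. It is a union of orthants and faces, like the projective tori of Benoist~\cite{Benoist}, and its properness depends on the bounded Levi factor.

\begin{proposition}\label{prop:levi}
For every even $q$, a diagonal subgroup $\Z^2<\PSL(2q,\R)$ acts properly and cocompactly on an open subset of $\R\PP^{2q-1}$ which contains an $\R\PP^{q-1}$ and whose complement is a union of copies of $\R\PP^{q-1}$.
\end{proposition}
\begin{proof}
Index the coordinates by $j\in\Z/2q$. Let $a\in\R^2$ multiply $e_j$ by $e^{\langle a,\omega_j\rangle}$, where $\omega_j=(\cos(\pi j/q),\sin(\pi j/q))$. Put $\epsilon_j=1$ and $\epsilon_{j+q}=-1$ for $1\le j\le q$, and define
\[
H_j=\langle e_j,e_{j+1},\dots,e_{j+q}\rangle,\qquad
\Omega=\R\PP^{2q-1}\setminus\bigcup_j\{[x]\in\PP(H_j):\epsilon_jx_jx_{j+q}\le0\}.
\]
Each removed set is closed, invariant, and a union of hyperplanes of $\PP(H_j)$. The \emph{weights} of $x$ are the $\omega_j$ with $x_j\ne0$. If $[x]\in\Omega$, they lie in no open half-plane bounded by a line through the origin. We prove the assertions for $\R^2$; they pass to any lattice.

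\emph{A plane in $\Omega$.} Consider the $q$-plane of vectors $x=(P(1),\dots,P(2q))$, with $P$ a polynomial of degree less than $q$. Let $x\ne0$ and $1\le j\le q$. If $x\in H_j$, then $P$ has $q-1$ roots outside $[j,j+q]$, so $x_jx_{j+q}>0$. If $x\in H_{j+q}$, its roots are $j+1,\dots,j+q-1$. Their number is odd, so $x_jx_{j+q}<0$. Thus $[x]\in\Omega$.

\emph{Properness.} Suppose that $a_m\to\infty$ and $[x_m]\to[x]\in\Omega$, with $a_m[x_m]\to[y]\in\Omega$. After extraction, $a_m/|a_m|\to u$, and the coordinates split into blocks of comparable growth. We apply the projective destination formula~\cite[Proposition~1.9]{CLSS}. It gives a block $V$ such that $x$ has no component in the faster blocks and $y$ has none in the slower blocks. Moreover $y_V$ is a multiple of $bx_V$, where the Levi factor $b$ is positive and diagonal.

The number $\langle u,\omega_j\rangle$ is constant on $V$. It is an upper bound on the weights of $x$ and a lower bound on those of $y$. By the half-plane condition it is zero. Hence $y\in H_j$ and $x\in H_{j+q}$ for some $j$, and
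\[
\epsilon_jy_jy_{j+q}>0,\qquad\epsilon_jx_jx_{j+q}<0.
\]
Both $e_j$ and $e_{j+q}$ then lie in $V$. Since $b$ is positive, the two products have the same sign, a contradiction.

\emph{Cocompactness.} Let $[x_m]\in\Omega$. The logarithm of the maximum norm of $ax_m$ is convex, piecewise linear and bounded below as a function of $a$, so it attains its minimum. Move $x_m$ to a minimum and scale it to norm one. The weights of its coordinates of modulus one then lie in no open half-plane. The same holds for the weights of a limit $x$.

If $[x]\in\Omega$, we are done. Otherwise $x\in H_j$ and $\epsilon_jx_jx_{j+q}<0$ for some $j$. Hence $x_m\notin H_j$ for large $m$. Take the one-parameter subgroup which fixes $e_j$ and $e_{j+q}$ and expands the coordinates outside $H_j$. Apply it until the largest of those coordinates of $x_m$ has modulus one. No other coordinate increases. A limit $x'$ of the resulting vectors lies outside $H_j$ and has $x'_jx'_{j+q}=x_jx_{j+q}$. The only other $H_i$ that can contain $x'$ is $H_{j+q}$, and there the sign is the permitted one. So $[x']\in\Omega$.
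\end{proof}

For $q=6$, for example, Theorem~\ref{thmB} says that no transverse group isomorphic to $\Z^2$ has a compact quotient $\Gamma\backslash\Omega_I$ in $\R\PP^{11}$. A singular Cartan direction and a choice of Levi signs produce a compact quotient there nevertheless.

\subsection{Further questions}
Three questions remain. The first is to decide case (b) of Theorem~\ref{thmC}, and to classify the principal ideals with an incidence sphere for the other real groups. The second concerns a transverse group which acts cocompactly on only some components of $\Omega_I$; our construction uses all of them. The third is suggested by Proposition~\ref{prop:levi}, whose signs have no evident complex analogue. If $q\ge3$ and a discrete group acts properly and cocompactly on an open subset of $\C\PP^{2q-1}$ containing a $\C\PP^{q-1}$, must it be Anosov?

\end{document}
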